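# Exact Max-Flow Oracles for Planar Digraphs with Near-Linear Preprocessing and Õ(√n) Query Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a planar digraph with polynomially bounded integer capacities. For every Q ∈ [1, √n], we give a deterministic oracle that returns exact maximum s,t-flow values in Õ(Q) time after Õ(n²/Q²) preprocessing. The best previous exact oracle needs more than n^{5/3} preprocessing to reach sublinear query time, and its query bound is never below n^{3/4}. We also give an exact dynamic oracle with Õ(n^{2/3}) update and query time. Finally, we detect negative cycles in dense distance graphs in time near-linear in their number of vertices.

## 1. Introduction

The input is an n-vertex planar digraph without parallel arcs, with integer capacities in [0, C], where C ≥ 2. Put L = log₂ C. We use a word RAM with Ω(log(nC))-bit words, and Õ hides factors polylogarithmic in n. A *max-flow oracle* returns the maximum s,t-flow value for any query pair s ≠ t.

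### Previous results

One pair can be solved in O(n log n) time [BK09, Eri10]. Łącki, Nussbaum, Sankowski and Wulff-Nilsen [ŁNSW12] solve all pairs in Õ(n²) time. They ask whether constant query time is possible after subquadratic preprocessing.

Karczmarz [Kar24] gave the first nontrivial oracles for the directed problem. His exact oracle has Õ(nr) preprocessing and Õ(n^{3/2}r^{−3/4}L²) query time, for r ∈ [1, n]. He also gave approximate static and dynamic oracles, listed in the table below. I know of no improvement on these bounds. They are still the ones cited for directed graphs in the October 2026 paper [FGMPP26].

More is known for undirected planar graphs. There is a static oracle with near-linear preprocessing and constant query time [BSW15], and an exact dynamic oracle with Õ(n^{2/3}) time per operation [INSW11]. There is also an approximate dynamic oracle with n^{o(1)} amortized time per operation [FGMPP26].

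### New results

All our algorithms are deterministic.

**Theorem 1.** For every Q ∈ [1, √n] there is an exact max-flow oracle with preprocessing time Õ(n²L²/Q²), space Õ(n²L/Q²), and query time Õ(QL²).

For C = poly(n), this gives Õ(√n) query time after Õ(n) preprocessing. It also gives Õ(n^ε) query time after truly subquadratic preprocessing, for every fixed ε > 0. Taking Q = (n²/k)^{1/3}, clipped to [1, √n], yields the following.

**Corollary 2.** The max-flow values of any k pairs can be computed in Õ((n + (nk)^{2/3} + k)L²) time.

**Theorem 3.** For every r ∈ [1, n] there is an exact max-flow oracle with Õ(nL²) preprocessing time that supports capacity changes in Õ(rL²) time and queries in Õ(nL²/√r) time. Both bounds are worst-case.

A matrix M with finite entries is *Monge* if M[i,j] + M[i′,j′] ≤ M[i,j′] + M[i′,j] whenever i < i′ and j < j′. A *Monge graph* is a digraph given as a union of *blocks*. A block consists of a sequence of row vertices, a sequence of column vertices, and a Monge matrix with constant-time access. The matrix gives the weight of an arc from each row vertex to each column vertex. The *size* of the graph is its number of vertices plus the total number of rows and columns.

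**Theorem 4.** Given a Monge graph of size N with integer weights at least −C, one can either report that it has a negative cycle or compute a feasible potential, in O(N polylog N · log C) time.

The dense distance graph of an r-division with few holes, in its standard representation [FR06, MW10], is a Monge graph of size Õ(n/√r). So Theorem 4 attains the bound that [Kar24] poses as the goal for this subproblem.

The table compares the bounds for C = poly(n), omitting logarithmic factors.

| Problem | [Kar24] | This paper |
|---|---|---|
| Query after near-linear preprocessing | n^{3/4}, approximate | n^{1/2}, exact |
| Exact query after n^{1+α} preprocessing | n^{3/2−3α/4} | n^{(1−α)/2} |
| n given pairs | n^{13/7} | n^{4/3} |
| Dynamic update and query | n^{6/7}, approximate | n^{2/3}, exact |
| Negative cycle in a dense distance graph | (n/√r)^{3/2} | n/√r |

Our oracles return values only. Unlike that of the exact oracle of [Kar24], our preprocessing time depends on log C. The constant-query question of [ŁNSW12] remains open.

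### Ideas and credit

As in [Kar24], we test a candidate flow value λ by looking for a negative cycle in the dual graph, with weights depending on λ. This reduction is due to Venkatesan; see [JV83, Eri10].

Theorem 4 adapts Li's padded-decomposition algorithm [Li25], which follows the scaling approach of [BNW22, BCF23]. We implement it with a local version of the Monge heap of [FR06]. This alone would not give Theorem 1, because [Kar24] spends quadratic time per piece to represent distances for all λ.

Two new observations remove that cost.

1. Distances for all λ are unnecessary. It suffices to store paths that are shortest *in a double cover* for one parameter μ ∈ (λ/2, λ), and to evaluate those same paths at λ (Lemma 10).
2. The re-evaluated lengths are no longer distances, but they still split into Monge blocks of near-linear total size (Lemmas 7 and 8).

Double covers were used for shortest-cycle problems in [Eri11]. Lemma 7 uses face potentials, as in [KNK93], and Topkis's monotonicity argument [Top78]. Storing exteriors of tuples of pieces comes from [CMT19]. Choosing s–t paths compatibly with a decomposition comes from [Kar24].

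## 2. Negative cycles in Monge graphs

Let Γ be a Monge graph of size N ≥ 2. In this section Õ hides factors polylogarithmic in N. A potential p is *feasible* for weights c if c(u,v) + p(u) − p(v) ≥ 0 on all arcs.

Let vol(v) be one plus the number of occurrences of v as a row or column, and extend vol additively to sets. The total volume is N.

The Monge property survives taking submatrices, transposing, and adding row or column offsets. So we may reverse Γ, apply a potential, or add a constant to all weights. We may also build Γ[X] in Õ(vol X) time, by sorting the occurrences of the vertices of X.

A *relaxation* computes min_u (d(u) + c(u,v)) for all v, given labels d. It takes O(N) time, since the column minima of a Monge matrix can be found in time linear in its number of rows and columns [AKMSW87].

**Lemma 5 (local searches).** Suppose the weights are nonnegative. After Õ(N) preprocessing, we can do the following.

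- Delete a vertex v in Õ(vol v) time.
- Run Dijkstra's algorithm from or to any remaining vertex, stop at any moment, and restore the structure. This costs Õ(vol S), where S is the set of settled vertices. The distance of the next vertex is available without settling it.

A full run of Dijkstra's algorithm from arbitrary initial labels takes Õ(N) time.

*Proof.* The construction follows [FR06, MNW18]. Consider one block M. A column is *live* if its vertex is neither deleted nor settled.

Build a balanced binary tree on the columns. Consider a node whose two children both have live columns. The minimum of row i over the live left columns, minus its minimum over the live right columns, is nondecreasing in i. This holds because M[i,j] − M[i,j′] is nondecreasing in i for all j < j′. Store the first row at which the difference is positive.

One descent now finds the live minimum of a row below a node, and O(log N) descents find it in any column interval. When a column dies, recompute the thresholds on its root path, bottom-up, by binary search. These operations take Õ(1) time.

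During a search, the *owner* of a column j, live or not, is the first settled row i minimizing d(i) + M[i,j]. By the Monge property the owner is nondecreasing in j, so each row owns an interval. Keep these intervals in a search tree. Keep the best live entry of each interval in a heap shared by all blocks. The heap minimum gives the next vertex to settle.

When a vertex is settled, its columns die and its rows are inserted. A dying column changes one heap item. When a row is inserted, the new owner of any column can be found by comparing its old owner with the new row. Binary search therefore finds the new row's interval. The insertion creates or trims O(1) intervals and removes some others, and each removal is charged to a creation in the same search. So a search costs Õ(vol S).

To restore the structure, undo all memory writes. Use a transposed copy for backward searches. Initial labels are handled as extra heap items. ∎

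Put γ = 1/(5⌈log₂ N⌉), and choose an integer J = O(log² N) with (1+γ)^J > N. To *cut* a path means to divide its vertex sequence into consecutive subpaths. The next lemma is a variant of Li's decomposition [Li25].

**Lemma 6 (padded cover).** Suppose the weights are nonnegative. Let X be a vertex set of volume m > 0, and let Δ > 0. In Õ(m) time we can find at most five subsets of X with these properties.

1. Their volumes sum to at most (1+2γ)m.
2. Each has volume at most 0.9m or is marked *narrow*. In a narrow set, every vertex reaches every other within distance Δ/2 in Γ[X].
3. Every path in Γ[X] of length at most Δ can be cut into at most 5(4J+1) subpaths, each inside one of the sets.

*Proof.* Put ρ = Δ/(4J). To *grow a ball*, outward or inward from a vertex, find the first i ≥ 0 such that the ball of radius (i+1)ρ has at most 1+γ times the volume of the ball of radius iρ. Call the smaller ball the *core* and the larger one the *pad*. By the choice of J we have i < J, so the pad has radius at most Δ/4.

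Start with Y = X and X⁺ = X⁻ = ∅. While vol Y > 3m/4, pick a vertex of Y and grow both of its balls in Γ[Y], alternating elementary steps of the two searches.

- As soon as one search finishes with a core of volume at most m/2, abort the other. Add the pad to X⁺ if the ball is outward, and to X⁻ if it is inward. Delete the core from Y and continue the loop.
- If both searches finish with cores of volume more than m/2, leave the loop. Call this the *heavy case*. Let B⁺, B⁻ be the outward and inward cores, and A⁺, A⁻ their pads.

Output X⁺, X⁻ and Y. In the heavy case, replace Y by the three sets

Y∖B⁺, A⁺∩A⁻, A⁺∖B⁻.

By Lemma 5, an iteration that deletes a core costs Õ(1) times the volume of that core. The heavy case occurs at most once. So the time is Õ(m).

The deleted cores have total volume at most m/4 + m/2. Hence

vol X⁺ + vol X⁻ ≤ (1+γ)(m − vol Y) ≤ 0.9m.

Outside the heavy case, vol Y ≤ 3m/4. In the heavy case, the first and third sets have volume below m/2, and the second is narrow. Their volumes sum to at most

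vol Y + vol(A⁺∖B⁺) + vol(A⁻∖B⁻) ≤ (1+2γ) vol Y.

This proves properties 1 and 2.

A path of length at most Δ can be cut greedily into at most 4J+1 paths of length at most ρ. Let P be one of them. Throughout the loop, P consists of a prefix in X⁻, a middle part in Y, and a suffix in X⁺, each possibly empty. Indeed, if a deleted outward core meets the middle part, then the middle part from its first core vertex onward lies in the pad, and we move it to the suffix. Inward cores are symmetric.

In the heavy case we cut the final middle part further. Before its first vertex in B⁺ it lies in Y∖B⁺. The rest lies in A⁺. That rest lies in A⁻ up to its last vertex in B⁻, and avoids B⁻ afterwards. So P is cut into at most five subpaths. ∎

**Proof of Theorem 4.** We first describe one scaling phase. Its input weights satisfy c ≥ −2ε. It either finds a feasible potential for c′ = c + ε, or correctly reports that c has a negative cycle. Put ℓ = c + 2ε ≥ 0.

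The phase calls Solve(V(Γ), N). The procedure Solve(X, k) computes a potential d on a nonempty set X as follows.

1. Set d = 0. If k < 1, go to step 4.
2. Apply Lemma 6 to X with weights ℓ and Δ = εk. For each nonempty resulting set Xᵢ, call Solve(Xᵢ, k/2) if Xᵢ is narrow, and Solve(Xᵢ, k) otherwise.
3. Repeat the following 5(4J+1) times, with weights c′. Improve the labels d by running Dijkstra's algorithm in each Γ[Xᵢ], using its recursively computed potential. Then improve them by one relaxation in Γ[X].
4. Check by a relaxation that d is feasible for c′ on Γ[X]. If so, return d. Otherwise stop the whole algorithm and report a negative cycle.

Suppose c has no negative cycle. We show that no check fails, using the following invariant.

(∗) Every simple path P in Γ[X] with c′(P) ≤ 0 has at most k arcs.

This holds initially and passes to subsets. Suppose P lies in a narrow set and c′(P) ≤ 0. Then c(P) ≤ −ε|P|, where |P| counts arcs. Since c ≤ ℓ, some path from the end of P to its start has c-weight at most εk/2. The resulting closed walk is nonnegative, so |P| ≤ k/2. Thus (∗) holds in every call.

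If k < 1, then (∗) and the absence of negative loops show that d = 0 is feasible. Otherwise, let d*(v) be the minimum c′-weight of a walk in Γ[X] ending at v, allowing the empty walk. It is attained by a simple path P with c′(P) ≤ 0. By (∗),

ℓ(P) = c′(P) + ε|P| ≤ εk.

By Lemma 6, P can be cut into at most 5(4J+1) subpaths, each inside some Xᵢ. Each round of step 3 processes one more subpath and the arc after it. Labels are always weights of walks, so step 3 ends with d = d*. This potential is feasible.

Each recursive call halves k or multiplies the volume by at most 0.9, so the depth is O(log N). Each level has total volume at most (1+2γ)^{O(log N)}N = O(N). A phase therefore takes Õ(N) time, whether or not a negative cycle exists.

Now multiply the input weights by N+1. Run O(log(NC)) phases, with ε ranging over decreasing powers of two down to 1, and apply each returned potential to the weights. If no phase reports a negative cycle, the final reduced weights are at least −1. Every simple cycle then has scaled weight at least −N. That weight is a multiple of N+1, so it is nonnegative.

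Finally, we hold a feasible potential for the scaled weights plus 1. One run of Dijkstra's algorithm computes, for each v, the minimum of (N+1)·weight(P) + |P| over paths P ending at v. Dividing by N+1 and rounding down gives the minimum original weight of such a path. These values form a feasible potential. ∎

## 3. Cuts and the double cover

### Normalization

View each edge as two opposite *darts*, giving capacity 0 to missing directions. Make the graph connected using edges of capacity 0. Replace each vertex of degree above 3 by a path, respecting the embedding, with capacity nC in both directions. Minimum cuts have capacity below nC, so their values are unchanged.

Next replace each dart capacity u by w = M₀u + 1, where M₀ exceeds the number of edges. An original minimum cut value is recovered by dividing by M₀ and rounding down.

The size grows by a constant factor. From now on G is a simple connected plane graph of maximum degree 3, with vertex set V, |V| = n, and positive integer dart weights w. Fix an integer Λ = poly(n)·C exceeding the total weight for every allowed choice of capacities.

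### The dual

Let D be the dual of G, and identify its faces with V. A dart of D corresponds to the dart of G that goes from its left face to its right face, and inherits its weight. Facial walks keep their face on the left.

For U ⊆ V, let δU be the set of edges of G with exactly one endpoint in U. Let D_U be the subgraph of D formed by the duals of edges with at least one endpoint in U.

Fix s ≠ t and a simple s→t path in G. Define θ to be 1 on the darts of this path, −1 on their reverses, and 0 elsewhere. Transfer θ to D, and put

w_λ = w − λθ.

A simple cycle Z of D is either a dart followed by its reverse, or is dual to the darts leaving the set S of faces on its left. In the first case θ(Z) = 0. In the second, θ(Z) = [s ∈ S] − [t ∈ S]. Define

λ(U) = min { w(Z) : Z is a simple cycle of D_U with θ(Z) = 1 },

with min ∅ = ∞. Some minimum s,t-cut has both sides connected, and is therefore dual to a simple cycle. So **λ(V) is the maximum s,t-flow value**.

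Every closed walk decomposes into simple cycles, each with w > 0 and θ ≤ 1. This gives the following fact.

**(F)** For real λ with 0 ≤ λ ≤ λ(U), every closed walk of D_U has nonnegative w_λ-weight. If moreover λ < λ(U), every nonempty closed walk has positive w_λ-weight.

### The double cover

The graph D̂ has vertex set V(D) × ℤ₂. A dart e from x to y lifts to the two darts from (x,i) to (y, i+θ(e)). The lifts inherit w, θ and the cyclic orders at vertices.

The sum of θ around a face v of D is [v = s] − [v = t]. Thus s and t each lift to one face, and every other face lifts to two faces with θ-sum zero. The graph D̂ is connected, because the walk around s has odd θ. Its Euler characteristic is 2·2 − 2 = 2. So **D̂ is a plane graph in which only two faces have nonzero θ-sum**.

Let D̂_U be the preimage of D_U. It depends only on the restriction of θ to D_U, and (F) holds for it by projection.

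Let ∂U be the set of vertices of D̂ whose projections are incident both to a face in U and to a face outside U. These are exactly the endpoints of the lifted duals of δU. If U and U′ are disjoint, every common vertex of D̂_U and D̂_{U′} lies in ∂U ∩ ∂U′.

### Scales

Let ν = |V(D̂)|. The *scales* are the numbers

μ = 2^j − 1/(2ν), for j = 0, …, ⌊log₂ Λ⌋.

There are Õ(L) scales, and none is an integer. For every integer λ ∈ [1, Λ], some scale satisfies μ < λ < 2μ.

Let μ < λ(U) be a scale, and let x, y lie in the same component of D̂_U. Write d(x,y) for their w_μ-distance in D̂_U. By (F), a shortest walk P is simple, so |θ(P)| < ν. Also,

2ν·w_μ(P) ≡ θ(P) (mod 2ν).

So all shortest x→y paths have the same θ-value K(x,y), which can be read off from d(x,y). For every τ, their w_τ-weight is

d(x,y) − (τ − μ)K(x,y).  (1)

## 4. Monge blocks that survive a change of parameter

In this section H is any connected plane multigraph with dart costs c and antisymmetric dart labels θ, satisfying three assumptions.

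- Every nonempty closed walk has positive cost.
- At most two faces have nonzero θ-sum.
- All shortest x→y paths have the same θ-value K(x,y).

Let d denote distance in H. A pair of vertex sequences is a *good block* if d is Monge on it and K is *additive* on it. Additive means that K is a function of the row plus a function of the column. On a good block, d − σK is Monge for every real σ.

A *staircase* is a 0/1-valued function of two indices that is monotone in each index, with a fixed direction for each.

**Lemma 7.** Let f ≠ g be faces of H. Let x₀, …, x_{a−1} list the facial walk of f backward, and let y₀, …, y_{b−1} list that of g forward. There are at most eight staircases on [0,a) × [0,b) such that every rectangle on which they are all constant is a good block.

*Proof.* Extend both sequences periodically to all integer indices.

*Step 1: flows.* A *unit flow* from x to y is an antisymmetric integer function z on darts that sends one unit from x to y. For x = y it is a circulation. Its cost is Σ_e c(e)·max(z(e), 0). The contribution of an edge with darts e and ē is convex in z(e), because c(e) + c(ē) > 0.

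A unit flow decomposes into a simple path and cycles, and all cycles have positive cost. Hence the cheapest unit flows are exactly the shortest paths. Also, only finitely many unit flows from x to y have cost below any given bound.

*Step 2: parametrization.* For 1 ≤ p ≤ a, let e_p be the dart x_p → x_{p−1} of f. For 1 ≤ p ≤ b, let e′_p be the dart y_{p−1} → y_p of g. Given integers i, j and an integer vector φ indexed by the other faces, define

- m(e_p) = ⌊(i−p)/a⌋ + 1,
- m(e′_p) = ⌊(j−p)/b⌋ + 1,
- m(e) = φ(h) for each dart e on any other face h.

Fix a unit flow z₀ from x₀ to y₀, and put

z(i,j,φ)(e) = z₀(e) + m(e) − m(ē).

Raising i by one adds the dart x_{i+1} → x_i. Raising j by one adds the dart y_j → y_{j+1}. Changing φ adds a circulation. So z(i,j,φ) is a unit flow from x_i to y_j.

Every integer circulation is a unique integer combination of the facial walks other than that of f. Thus (k,φ) ↦ z(i, j+kb, φ) is a bijection onto the unit flows from x_i to y_j. Adding 1 to every m(e) changes nothing, so

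z(i+a, j+b, φ+**1**) = z(i,j,φ).  (2)

*Step 3: submodularity.* Let F(i,j,φ) be the cost of z(i,j,φ). Each m(e) is a nondecreasing function of one coordinate of (i,j,φ). It therefore commutes with coordinatewise minimum ∧ and maximum ∨. For convex ψ, the function (u,v) ↦ ψ(u−v) is submodular. Summing over the edges gives

F(ξ∧η) + F(ξ∨η) ≤ F(ξ) + F(η).  (3)

Put E(i,j) = min_φ F(i,j,φ). The minimizers form a nonempty finite set, which is closed under ∧ by (3). Let φ_{i,j} be the least one.

Let i ≤ i′ and j ≤ j′. Applying (3) to minimizers at (i,j′) and (i′,j) shows that E is Monge on ℤ². Applying it to φ_{i,j} and φ_{i′,j′} shows that their meet is a minimizer at (i,j). Together with (2), this gives

φ_{i,j} ≤ φ_{i′,j′} and φ_{i+a,j+b} = φ_{i,j} + **1**.  (4)

*Step 4: the staircases.* By Step 2,

d(x_i, y_j) = min_k E(i, j+kb) = min_k E(i−ka, j).

Let k(i,j) be the least minimizing k. In a Monge matrix, the position of the first minimum of a row is nondecreasing in the row. Likewise, the position of the last minimum of a column is nondecreasing in the column. The two expressions above therefore show that k(i,j) is nondecreasing in i and nonincreasing in j.

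Put k₀ = k(0,0). By (2) and the definition of k, we have k(a,0) = k₀+1 and k(0,b) = k₀−1. So on [0,a) × [0,b) the function k takes values in {k₀−1, k₀, k₀+1}. It is determined by two staircases.

Fix one of these three values k, and a face h ∉ {f,g} with nonzero θ-sum. By (4), the function (i,j) ↦ φ_{i,j+kb}(h) is monotone, and on our range it lies between φ_{0,kb}(h) and φ_{0,kb}(h) + 1. It is therefore determined by one staircase. This adds at most six staircases.

*Step 5: good rectangles.* Consider a rectangle on which all these staircases are constant. There k is constant, so d(x_i,y_j) = E(i, j+kb) is Monge.

The value K(x_i,y_j) equals the linear functional ½ Σ_e θ(e)z(e) at the flow z = z(i, j+kb, φ_{i,j+kb}). Up to a constant, this is Σ_e m(e)θ(e). The darts of f contribute a function of i, and those of g contribute a function of j. Any other face h contributes φ_{i,j+kb}(h) times its θ-sum, which is constant on the rectangle. So K is additive. ∎

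**Lemma 8.** Suppose we are given O(1) facial walks of H, of total length β, and the values d and K between their vertices. In Õ(β²) time we can partition the ordered pairs of distinct positions on these walks into good blocks with Õ(β) rows and columns in total.

*Proof.* First consider two distinct faces, listed as in Lemma 7. Place their index rectangle in a square whose side q is the least sufficient power of two. Test whether the current rectangle is good by checking its adjacent 2×2 submatrices. If it is not, recurse on the four quadrants. A single entry is always good.

At depth p the square is a 2^p × 2^p grid of cells. A staircase is nonconstant on at most one cell of each diagonal in the appropriate direction, hence on at most 2^{p+1} cells. By Lemma 7, we examine O(2^p) cells at depth p, each of side q/2^p. The output has O(q log q) rows and columns, and the time is O(q²).

For pairs of positions on the same face, halve its walk recursively. For sibling intervals I and I′, apply the same procedure to I × I′ and to I′ × I, listing rows backward and columns forward.

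To bound this, insert an edge inside the face, joining the first and last corners of I. This edge is used only in the analysis. Give its darts costs so large that no shortest path uses them and all nonempty closed walks remain positive. Choose its label so that one of the two new faces has θ-sum zero. Now I and I′ lie on distinct faces, the three assumptions hold, and d and K are unchanged. So the previous bound applies with q = O(|I| + |I′|). Summing over all intervals and pairs of faces proves the lemma. ∎

## 5. Summaries and how to merge them

Call U ⊆ V a *region* if G − U has at most h₀ = 765 components. We do not require G[U] to be connected.

A *summary* of a region U, for the fixed θ, stores λ(U). For every scale μ < λ(U), it also stores a family of blocks on ∂U, with their values of d and K as defined in Section 3. We require the following.

- The blocks are good.
- They cover all ordered pairs of distinct vertices of ∂U that lie in the same component of D̂_U.
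- They have Õ(|δU|) rows and columns, and O(|δU|²) entries, in total.

A summary depends only on w and θ restricted to D_U. For a singleton U, the graph D_U has at most three edges, so a summary can be computed directly in Õ(L) time.

**Lemma 9.** Let U be a region and μ < λ(U) a scale. Given δU, the values of θ on δU, and all distances d between vertices of ∂U, the blocks for μ can be computed in Õ(1 + |δU|²) time.

*Proof.* Let H be a component of D̂_U, with costs w_μ. The θ-sum of a face of H is the total θ-sum of the faces of D̂ inside it. Together with Section 3, this shows that H satisfies the three assumptions of Section 4.

Call a face of H a *hole* if it contains a face of D̂ lying over V∖U. Consider a component of G − U and a vertex v in it. Any face over this component can be joined to a face over v by crossing only edges outside D̂_U. At most two faces lie over v. Hence H has at most 2h₀ holes.

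If a dart of H has a face over U on its left in D̂, then that face's entire boundary lies in H. It is therefore a face of H and is not a hole. Every other dart of H lies on a hole, and is a lifted dual of an edge of δU with U on its right.

So the hole walks of all components have total length 2|δU| and visit all of ∂U. They use only lifted duals of δU. We can therefore trace them by sorting those darts according to the cyclic order at each vertex.

The finite distances tell us which holes belong to the same component, and they determine K. Apply Lemma 8 to each component. ∎

**Lemma 10 (merging).** Let U be the disjoint union of regions U₁, …, U_q whose summaries are given. Put β = q + Σ|δUᵢ|.

(a) We can compute λ(U) in Õ(βL²) time.

(b) If U is a region, we can compute its summary in Õ(β²L²) time.

*Proof.* Let λ₀ = minᵢ λ(Uᵢ), so that λ(U) ≤ λ₀. For a scale μ < λ₀ and a number τ, let Γ(μ,τ) be the union of the blocks stored for μ in all q summaries, with weights (1).

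The blocks are good, so Γ(μ,τ) is a Monge graph of size Õ(β). Each of its arcs stands for a w_μ-shortest path in some D̂_{Uᵢ}, and has the w_τ-weight of that path.

**Claim.** Let λ be an integer with 1 ≤ λ ≤ min(λ₀, Λ), and let μ be a scale with μ < λ < 2μ. Then λ(U) < λ if and only if Γ(μ,μ) or Γ(μ,λ) has a negative cycle.

Suppose Γ(μ,τ) has a negative cycle for some τ ∈ {μ,λ}. It projects to a closed walk of D_U with negative w_τ-weight. By (F), λ(U) < τ ≤ λ.

Conversely, suppose λ* = λ(U) < λ. Let Z be a simple cycle of D_U with θ(Z) = 1 and w(Z) = λ*. Since λ* < λ₀, no single D_{Uᵢ} contains Z. Assign each dart of Z to a graph D_{Uᵢ} containing it, and split Z wherever the assignment changes. Let x be one of the splitting vertices.

The cycle Z lifts to a path from (x,0) to (x,1). Each lifted segment joins two distinct vertices of the corresponding ∂Uᵢ. Replace every segment by a w_μ-shortest path in D̂_{Uᵢ} with the same endpoints. We obtain a walk Z′ from (x,0) to (x,1), represented by stored arcs, with

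w_μ(Z′) ≤ λ* − μ.

If λ* < μ, this weight is negative.

Otherwise μ < λ* < 2μ. The value θ(Z′) is odd, because Z′ joins (x,0) to (x,1). If θ(Z′) ≤ −1, then w_μ(Z′) ≥ μ > λ* − μ, a contradiction. Hence θ(Z′) ≥ 1, and

w_λ(Z′) = w_μ(Z′) − (λ−μ)θ(Z′) ≤ λ* − λ < 0.

The same argument applies to the other lift of Z, from (x,1) to (x,0). Concatenating the two walks gives a negative closed walk in Γ(μ,μ) in the first case, and in Γ(μ,λ) in the second. This proves the claim.

(a) The weights of both graphs are multiples of 1/(2ν), with absolute value at most poly(n)·C. By Theorem 4, the test in the claim takes Õ(βL) time. First test λ = min(λ₀, Λ). If λ(U) ≥ λ, then λ(U) = λ₀, because every finite value of λ(·) is below Λ. Otherwise find the positive integer λ(U) by binary search, using Õ(L) tests.

(b) Compute λ(U), and consider each scale μ < λ(U). Splitting paths as above shows that Γ(μ,μ) and D̂_U have the same distances between vertices of ∂U. Compute a feasible potential by Theorem 4. Run Dijkstra's algorithm from each vertex of ∂U using Lemma 5, and then apply Lemma 9. This costs Õ(βL + β²) per scale. ∎

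## 6. A hierarchy of connected regions

We use Miller's theorem [Mil86] in the following form. Suppose a 2-connected plane graph has m vertices, faces of bounded size, and nonnegative face weights, none exceeding 2/3 of the total. Then one can find, in O(m) time, a simple cycle of length O(√m) with at most 2/3 of the weight on each side.

**Lemma 11.** Let G[U] be connected, with vertex weights in {0,1,2,3} of total W ≥ 18. In O(|U|) time we can partition U into at most four connected parts, each of weight at most 2W/3, cutting O(√|U|) edges.

*Proof.* Take a weighted centroid of the tree of 2-edge-connected components of G[U]. This is a component B such that each component of G[U] − B has weight at most W/2. If B is a single vertex, use B and these at most three components as the parts.

Otherwise B is 2-connected, since it is bridgeless with maximum degree 3. At most one component of G[U] − B attaches to each vertex of B. Move the weight of each such component to its attachment vertex. Every vertex weight is now at most W/2 + 3 ≤ 2W/3.

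The dual of B, with every edge subdivided, is a simple 2-connected plane graph with faces of size at most 6. Miller's cycle in this graph splits B into two connected parts. Put each attached component in the part containing its attachment vertex. ∎

Write ‖U‖ = |U| + |δU|².

**Lemma 12.** In Õ(n) time we can build a tree of vertex sets, called *pieces*, of depth O(log n). Its root is V, its leaves are singletons, and each non-leaf piece is partitioned by its O(1) children. Moreover:

(a) every piece is connected and is a region;

(b) the sum of ‖U‖ over all pieces is O(n log n);

(c) ‖U′‖ = O(‖U‖) whenever U′ is a descendant of U.

*Proof.* If 2 ≤ |U| < 18, split U into singletons. For larger U, mark one edge of δU leading to each component of G − U. Then perform four rounds. Each round applies Lemma 11 to every current part of weight at least 18. The weight of a vertex is:

- 1 in the first round;
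- its number of incident edges of δU in the second and third rounds;
- its number of incident marked edges in the fourth round.

This gives at most 256 connected children, each with at most 2|U|/3 vertices. The depth and time bounds follow.

Let h(U) be the number of components of G − U, and let U′ be a child of U. A component of G − U whose marked edge ends in a sibling of U′ is joined to that sibling in G − U′. Hence

h(U′) ≤ max(17, 2h(U)/3) + 255.

Singletons have h ≤ 3, and h(V) = 0. By induction h ≤ 765 for all pieces, which proves (a).

For an absolute constant κ, the children U′ of U satisfy

|δU′| ≤ |δU|/2 + κ√|U| and Σ|δU′| ≤ |δU| + 2κ√|U|.

Iterating the first inequality proves (c). Multiplying the two gives

Σ|δU′|² ≤ ½(|δU| + 2κ√|U|)² ≤ ¾|δU|² + 6κ²|U|.

The pieces at any one depth are disjoint. By induction, the sum of |δU|² at each depth is at most 24κ²n. This proves (b). ∎

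### Choosing the s–t paths

For every non-leaf piece, choose O(1) edges that join its children into a tree. Together these edges form a spanning tree T of G, and T[U] is connected for every piece U. Only O(log n) edges of T lie in δU, because each was chosen at a proper ancestor of U.

From now on, θ is always defined by the s→t path in T. Its value on any dart can be computed in constant time from preorder and postorder numbers.

Suppose s, t ∉ U, where U is a piece. The path either avoids U or meets it in a single subpath. So the restriction of θ to D_U is either zero or determined by an entry edge and an exit edge in T ∩ δU. Call such a restriction a *type* of U. Each piece has O(log² n) types, and the type for a given pair can be found in O(log n) time.

Compute a summary for every piece and every type, bottom-up, using Lemma 10(b). A type of a piece determines the types of its children. By Lemma 12(c), a piece U costs Õ(‖U‖L²) time. By Lemma 12(b), the total time is Õ(nL²) and the total space is Õ(nL).

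## 7. The oracles

Fix r ∈ [1, n]. A piece U is *large* if ‖U‖ > 10r. Singletons are never large. A piece is *top* if all its proper ancestors are large. A top piece that is not large is a *cell*.

The cells partition V. By Lemma 12(b), there are Õ(n/r) large pieces, and hence Õ(n/r) top pieces. By Lemma 12(c), every piece U contained in a cell has ‖U‖ = O(r), and so |δU| = O(√r).

**Proof of Theorem 1.** Put r = Q².

*Preprocessing.* For every ordered pair (A,B) of top pieces that are equal or disjoint, define its exterior

X(A,B) = V∖(A∪B).

This is a region, because A and B are connected. Its boundary edges lie in δA ∪ δB.

For s ∈ A and t ∈ B, the restriction of θ to D_{X(A,B)} depends only on (A,B). It is zero if A = B. Otherwise it is determined by the unique path of T from the subtree T[A] to the subtree T[B]. We store one summary of X(A,B), for this restriction.

Compute these summaries in increasing order of the sum of the depths of A and B. The exterior X(V,V) is empty. For any other pair, let A′ and B′ be the parents of A and B, and choose an earlier pair as follows.

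- If A′ = B′, use (A′,A′).
- Otherwise A′ is disjoint from B, or B′ is disjoint from A. Use (A′,B) or (A,B′) accordingly.

In each case, X(A,B) is the disjoint union of the earlier exterior and O(1) children of A′ or B′. These children avoid A ∪ B, so their summaries are available for the required types. Lemma 10(b) computes the new summary in Õ((‖A′‖ + ‖B′‖)L²) time.

There are Õ(n/r) top pieces, and every piece has O(1) children. By Lemma 12(b), the total time over all pairs is Õ((n/r)·nL²). The same sum bounds the space by Õ((n/r)·nL). These bounds also cover the preprocessing of Section 6.

*Query.* Let A and B be the cells containing s and t. Partition V into:

- the exterior X(A,B);
- the singletons {s} and {t};
- the maximal pieces that lie in A or in B and contain neither s nor t.

There are O(log n) parts, each with O(√r) boundary edges. Compute the two singleton summaries directly and look up the others. Lemma 10(a) returns λ(V), the maximum flow value, in Õ(√r·L²) = Õ(QL²) time. ∎

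**Proof of Theorem 3.** Maintain summaries, for all types, only for the cells and their descendants. The hierarchy, the tree T and the scales do not depend on the current capacities.

A capacity change alters the weight of one dart uv of G. It affects only the O(log n) maintained pieces that contain u or v. Recompute their summaries bottom-up by Lemma 10(b), in Õ(rL²) time.

For a query, partition V into {s}, {t}, and the maximal maintained pieces that contain neither s nor t. There are Õ(n/r) parts, each with O(√r) boundary edges. Lemma 10(a) computes λ(V) in Õ(nL²/√r) time. ∎

Taking r = n^{2/3} gives Õ(n^{2/3}L²) worst-case time for both operations.
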